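# Spherical configurations over finite fields in every dimension $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in large characteristic, for every $d\ge3$, a dense subset of $\mathbb F_q^d$ contains a positive proportion of the congruent copies of every spherical configuration. The constants depend only on the density and the number of points. In fixed characteristic this fails, in every dimension $d\ge3$, for seven points on a circle. For the $(k+2)$-point configurations of Lyall, Magyar and Parshall, we also lower the required dimension from $2k+6$ to $2k+3$ in all odd characteristics.

## 1. Introduction

Throughout, $q=p^r$ is odd and $V=\mathbb F_q^d$ carries a nondegenerate symmetric bilinear form, for example the dot product. Put $Q(x)=\langle x,x\rangle$. A set $X\subset V$ is *spherical* if $Q(x-z)$ is constant on $X$ for some $z\in V$. It *spans $k$ dimensions* if $\dim\operatorname{span}(X-X)=k$. A *congruent copy* of $X$ is its image under a *rigid motion* $y\mapsto x+gy$, with $g\in O(V)$. For $A\subset V$ let
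$$\Lambda(X;A)=\mathbb P_{x\in V,\ g\in O(V)}(x+gX\subset A).$$

### Previous results

Let $|A|\ge\alpha q^d$, and let $X$ be spherical, with $n$ points spanning $k$ dimensions.

Lyall, Magyar and Parshall [LMP] proved that $A$ contains $\gg_{\alpha,k}q^{(k+1)d-k(k+1)/2}$ isometric copies of $X$ if $n=k+2$, $d\ge2k+6$ and $q$ is large. They also showed that for each non-spherical configuration, some dense set contains no congruent copy of it.

Sun [S, Theorem 1.1] obtained this order of congruent copies for every $n$, when $q$ is a large prime and
$$d\ge\max\{(2(n-k)+12)(15(n-k)+423),\ 4k^2+12k+7\}.$$
He assumes that $X$ has *complexity at most $C$*: its barycentric coordinates with respect to some affine basis in $X$ lie in $\{-C,\dots,C\}$. His constants depend on $C$. He asks whether this dependence can be removed, and what the optimal dimension is [S, Questions 1.2 and 1.3].

### New results

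**Theorem 1.** For $n\ge2$ and $\alpha>0$ there are $p_0,c>0$, depending only on $n$ and $\alpha$, with the following property. Let $p\ge p_0$, $r\ge1$ and $d\ge3$. If $X\subset V$ is any spherical set of $n$ points and $|A|\ge\alpha q^d$, then $\Lambda(X;A)\ge c$. If $X$ spans $k$ dimensions, then $A$ contains at least $c\,q^{(k+1)d-k(k+1)/2}$ congruent copies of $X$.

This answers Sun's first question. It answers his second for $k\ge3$, where even $d=k$ is allowed. For cyclic quadrilaterals the dimension drops from $10$ to $3$. For five concyclic points it drops from $8424$ to $3$, with no complexity assumption. Degenerate configurations and spheres of radius zero are included.

The hypothesis that $p$ is large cannot be replaced by the hypothesis that $q$ is large.

**Theorem 2.** Let $p$ be any odd prime, $r\ge23$ and $d\ge3$. There are a seven-point set $X$, lying on a circle of nonzero radius in a nondegenerate plane of $V$, and a colouring of $V$ with at most $p^{22d+3}$ colours, such that no congruent copy of $X$ is monochromatic. In particular, $X$ is avoided by a set of density at least $p^{-22d-3}$, however large $r$ is.

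For the configurations of [LMP] we obtain an improvement in every odd characteristic.

**Theorem 3.** If $n=k+2$ and $d\ge2k+3$, the conclusions of Theorem 1 hold for all odd $q\ge q_0(k,\alpha)$.

We do not settle $d=2$, and our proof of Theorem 1 gives no explicit constants.

### Method

As in [S], we approximate $1_A$ by a nilsequence $F\circ\phi$, but we work on all of $V$ instead of on a sphere. Along a polynomial family of rigid motions, the tuples $(\phi(x+gv))_{v\in X}$ equidistribute in a subnilmanifold. The main new step (Section 4) shows that this subnilmanifold contains the diagonal points $(\phi(x),\dots,\phi(x))$. We treat $\phi$ as a $p$-adic object, pass to residue characteristic zero in the manner of Ax and Kochen, and average over a compact rotation group. Leibman's nilpotent recurrence theorem then gives a lower bound independent of the nilmanifold.

### Quadratic spaces

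We use Witt's extension theorem freely, and also the fact that every nondegenerate quadratic space over $\mathbb F_q$ of dimension less than $d$ embeds in $V$. For $d\ge3$ write
$$V=\operatorname{span}(e_+,e_-)\perp W,\qquad Q(e_\pm)=0,\quad\langle e_+,e_-\rangle=1.$$
For $a\in W$, the Eichler transformations
$$E_\pm(a)v=v+\langle v,e_\pm\rangle a-\langle v,a\rangle e_\pm-\tfrac12Q(a)\langle v,e_\pm\rangle e_\pm$$
belong to $SO(V)$.

## 2. Control by a Gowers norm

In this section $u\preceq v$ means $u\le C(v+1/q)^\kappa$, where $C$ and $\kappa\in(0,1]$ depend only on $d$ and $n$. This relation is transitive, and by Jensen's inequality it is preserved by averaging.

**Proposition 4.** For $d\ge3$ and $n\ge2$ there is $s=s(d,n)\ge1$ such that, for distinct $v_1,\dots,v_n\in V$ and $f_i:V\to[-1,1]$,
$$\Big|\mathbb E_{x,g}\prod_if_i(x+gv_i)\Big|\preceq\min_i\|f_i\|_{U^{s+1}(V)}.$$

*Proof.* We bound the average in terms of $f=f_1$, and may assume $q>4n$. For nonzero $v,\xi\in V$,
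$$\mathbb P_g(\langle gv,\xi\rangle=0)\le4/q.\tag{2.1}$$
Indeed, the orbit $\{y\ne0:Q(y)=Q(v)\}$ has at least $q^{d-1}/2$ points. Since $Q$ is not identically zero on $\xi^\perp$, at most $2q^{d-2}$ of them lie in $\xi^\perp$.

Put $\Delta_hf(x)=f(x)f(x+h)$. For subspaces $H_1,\dots,H_m$ let
$$[f]_{H_1,\dots,H_m}=\mathbb E_{x\in V,\ h_i\in H_i}\Delta_{h_1}\cdots\Delta_{h_m}f(x).$$
This is the $2^m$-th power of a box seminorm.

*Step 1: reduction to lines.* We use Bergelson's PET induction. For a nonempty set $\mathcal P$ of nonzero polynomials $at^2+bt$, with $a,b\in V$, put
$$M(\mathcal P)=\mathbb E_g\max_{|f_P|\le1}\Big|\mathbb E_{x\in V,\,t\in\mathbb F_q}f(x)\prod_{P\in\mathcal P}f_P(x+gP(t))\Big|,$$
where the $f_P$ are real.

By (2.1), choose $g_1$ with $\langle g_1(v_i-v_1),e_+\rangle\ne0$ for all $i>1$. Choose $a_*\in W$ with $Q(a_*)\neq0$. In the original average, replace $g$ by $gE_+(ta_*)g_1$, average over $t$, and shift $x$. The polynomials $E_+(ta_*)g_1(v_i-v_1)$ are nonconstant. So the average is bounded by some $M(\mathcal P)$ with $|\mathcal P|<n$.

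Suppose $P_0\in\mathcal P$ has quadratic coefficient $a_0\ne0$. Shift $x$ by $-gP_0(t)$, remove $f_{P_0}$ by Cauchy–Schwarz, and shift back. Absorb constant terms into the functions and merge repeated polynomials. Besides $f(x)$, the resulting average involves the family
$$\mathcal P_h=(\mathcal P\setminus\{P_0\})\cup\{at^2+(b+2h(a-a_0))t:\ at^2+bt\in(\mathcal P\cup\{0\})\setminus\{P_0\}\},$$
where $h\in\mathbb F_q$ is the differencing parameter. This family contains $0$ for at most $|\mathcal P|$ values of $h$. Hence
$$M(\mathcal P)^2\le M(\mathcal P_h)+|\mathcal P|/q$$
for some $h$ with $0\notin\mathcal P_h$.

The number of members with quadratic coefficient $a_0$ has dropped by one. No new nonzero quadratic coefficient has appeared, and the size has at most doubled. Eliminating the nonzero quadratic coefficients one at a time, we reach a family $\{b_1t,\dots,b_mt\}$ with all $b_i\ne0$ in boundedly many steps.

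Now substitute $t=t_1+\dots+t_m$ and shift $x$ by $-\sum t_igb_i$. The $i$-th auxiliary function no longer depends on $t_i$. So $m$ applications of Cauchy–Schwarz give
$$M(\mathcal P)\preceq\mathbb E_g[f]_{\ell_1,\dots,\ell_m},\qquad\ell_i=\mathbb F_q\,gb_i.$$

*Step 2: concatenation.* Let $(H,\mathbf K)$ be a random tuple of subspaces, where $\mathbf K$ has $j$ entries, and let $(H',\mathbf K')$ be an independent copy. Then
$$\big(\mathbb E[f]_{H,\mathbf K}\big)^{2\cdot4^j}\le\mathbb E[f]_{H+H',\mathbf K,\mathbf K'}.\tag{2.2}$$
This is Kuca's form [K, Lemma 2.2] of Tao–Ziegler concatenation, and we recall the proof. Pull out the factor $f(x)$ and apply Cauchy–Schwarz in $x$. This bounds $(\mathbb E[f]_{H,\mathbf K})^2$ by the average of
$$f(x+h)f(x+h')\prod_{\omega\ne0}\Delta_hf(x+\omega\cdot\mathbf k)\,\Delta_{h'}f(x+\omega\cdot\mathbf k'),$$
where $\omega\in\{0,1\}^j$ and $h,h',\mathbf k,\mathbf k'$ range over $H,H',\mathbf K,\mathbf K'$. For $j=0$ this is (2.2). Otherwise fix the subspaces and $h,h'$. The Gowers–Cauchy–Schwarz inequality bounds the average by $[\Delta_{h'-h}f]_{\mathbf K,\mathbf K'}^{1/4^j}$, and Hölder's inequality gives (2.2).

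Consider any random tuple of lines, each of which lies in any fixed hyperplane with probability at most $4/q$. We claim that $\mathbb E[f]_{\ell_1,\dots,\ell_m}\preceq[f]_{V,\dots,V}$ for all $f:V\to[-1,1]$, with boundedly many copies of $V$.

Induct on $m$. Put $\mathbf K=(\ell_2,\dots,\ell_m)$, and let $J$ be the least power of two with $J\ge d$. Iterating (2.2) gives, with independent copies,
$$\mathbb E[f]_{\ell_1,\mathbf K}\preceq\mathbb E[f]_{\ell_1^{(1)}+\dots+\ell_1^{(J)},\mathbf K^{(1)},\dots,\mathbf K^{(J)}}.$$
The sum of lines equals $V$ except with probability at most $4d/q$, so we may replace it by $V$. If $m>1$, condition on $\mathbf K^{(2)},\dots,\mathbf K^{(J)}$ and apply the induction hypothesis to the derivatives of $f$ along $V,\mathbf K^{(2)},\dots,\mathbf K^{(J)}$. This replaces $\mathbf K^{(1)}$ by copies of $V$. Repeating for the other $\mathbf K^{(i)}$ proves the claim.

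The proposition follows from the claim, (2.1), and the monotonicity of the Gowers norms. ∎

## 3. Tools on nilmanifolds

A *nilmanifold* is $G/\Gamma$, with $G$ a connected, simply connected nilpotent Lie group and $\Gamma$ a lattice. We use Mal'cev coordinates [M], in which $G=\mathbb R^m$, $\Gamma=\mathbb Z^m$, and the identity is the origin. Multiplication, inversion, $\exp$ and $\log$ are polynomial over $\mathbb Q$, and
$$(yz)_j=y_j+z_j+(\text{a polynomial in the earlier coordinates}).\tag{3.1}$$

A closed connected subgroup $H$ is *rational* if $H\cap\Gamma$ is a lattice in $H$. A *horizontal character* of $H$ is a continuous homomorphism $\eta:H\to\mathbb R$ with $\eta(H\cap\Gamma)\subset\mathbb Z$. It is *primitive* if equality holds. Its kernel is rational.

A *polynomial orbit of degree at most $D$* is a map $\phi:\mathbb F_p^N\to G/\Gamma$ of the form $\phi(z\bmod p)=u(z)\Gamma$, where the coordinates of $u:\mathbb Z^N\to G$ are real polynomials of degree at most $D$. Left translation, and precomposition with polynomial maps of bounded degree over $\mathbb F_p$, keep the degree bounded. Here "bounded" always means independently of $p$ and $N$. We regard $V$ as $\mathbb F_p^{rd}$.

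Expansion in binomial coefficients gives the following fact.

$(\ast)$ *An integer-valued polynomial on $\mathbb Z^N$ of degree less than $p$ has rational, $p$-integral coefficients.*

**Lemma 5.** Given $s\ge1$ and $\varepsilon\in(0,1)$, there are $p_1,D,L$ and a metrized nilmanifold $G/\Gamma$ of step at most $s$ with the following property. If $p\ge p_1$, $N\ge1$ and $f:\mathbb F_p^N\to[0,1]$, then $\|f-F\circ\phi\|_{U^{s+1}}\le\varepsilon$ for some polynomial orbit $\phi$ of degree at most $D$ and some $L$-Lipschitz $F:G/\Gamma\to[0,1]$.

*Proof.* We use the inverse theorem of Candela and Szegedy [CS, Theorem 1.6]. It says that a $1$-bounded function on a finite abelian group with $U^{s+1}$ norm at least $\varepsilon$ has inner product at least $\delta=\varepsilon^{2^{s+1}}/2$ with some $1$-bounded $F\circ\phi$. Here $\phi$ is a morphism into one of finitely many $s$-step compact finite-rank nilspaces $Y$. The list of nilspaces and the Lipschitz bound for $F$ depend only on $s,\varepsilon$.

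We check that $\phi$ is a polynomial orbit when $p$ is large (compare [CS, Remark 1.11]). Let $\Theta_i(Y)$ be the identity component of the group of translations of height $i$. We need these facts from the Antolín Camarena–Szegedy theory; see [C1, §3.2] and [C2, §2.9], in particular Theorem 2.9.10 there.

* $Y$ is a principal bundle over its $(s-1)$-step factor $Y'$, for a compact abelian Lie group $Z$. Two morphisms $\mathbb Z^N\to Y$ with the same projection differ by a polynomial $\mathbb Z^N\to Z$ of degree at most $s$.
* The $\Theta_i(Y)$ are Lie groups forming a filtration of degree at most $s$. We have $Z^0\subset\Theta_s(Y)$, and $\Theta_i(Y)\to\Theta_i(Y')$ is onto.
* If $u:\mathbb Z^N\to\Theta_1(Y)$ is polynomial for this filtration, then $z\mapsto u(z)y$ is a morphism for each $y\in Y$.
* $\Theta_1(Y)$ is transitive on each of the finitely many components of $Y$.

We claim that for $p$ large in terms of $Y$, every morphism $\phi:\mathbb F_p^N\to Y$ equals $u(z)\phi(0)$ for such a polynomial $u$ with $u(0)=1$. Equivalently, $u$ has a Taylor expansion
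$$u(z)=\prod_{1\le|a|\le s}u_a^{\binom za},\qquad u_a\in\Theta_{|a|}(Y).$$

The case $s=0$ is trivial. In general, apply the claim to $Y'$ and lift the Taylor coefficients. This gives $\phi(z)=u'(z)\phi(0)+P(z)$, where $P(z)=\sum_{1\le|a|\le s}\binom za\zeta_a$ with $\zeta_a\in Z$. For large $p$, choose $M\equiv1\pmod p$ divisible by $s!\,[Z:Z^0]$. Each $\binom{Mz}{a}$ in this sum is divisible by $[Z:Z^0]$, so $P(Mz)\in Z^0$. Since $\phi(z)=\phi(Mz)$, the polynomial $u(z)=P(Mz)u'(Mz)$ proves the claim.

By [M], each component of $Y$ is a nilmanifold of a quotient of the universal cover of $\Theta_1(Y)$. Lifting the $u_a$ to this cover shows that $\phi$ is a polynomial orbit of bounded degree.

Now start with $f_0=0$. If $\|f-f_j\|_{U^{s+1}}>\varepsilon$, let $\psi_j$ be the real part of a correlating function, and let $f_{j+1}$ be $f_j+\delta\psi_j$ truncated to $[0,1]$. Then $\|f-f_{j+1}\|_2^2\le\|f-f_j\|_2^2-\delta^2$, so the process stops within $\delta^{-2}$ steps. The final function has the required form on a fixed product of nilmanifolds. ∎

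**Lemma 6.** Let $\phi_\nu:\mathbb F_{p_\nu}^{N_\nu}\to G/\Gamma$ be polynomial orbits of bounded degree, with $p_\nu\to\infty$ and $\phi_\nu(0)=\Gamma$. There is a rational subgroup $H$ such that, along a subsequence, $\phi_\nu$ takes values in $H\Gamma/\Gamma$ and its distribution converges to Haar measure there.

*Proof.* Choose a rational $H$ of least dimension such that, along a subsequence, the $\phi_\nu$ have polynomial lifts $u_\nu$ of bounded degree with values in $H$. Suppose equidistribution fails. Then there are a smooth function of mean zero on $H/(H\cap\Gamma)$ and a further subsequence along which its averages stay away from zero. The same holds for its averages along the lines $t\mapsto z+tz'$, for a proportion of pairs $(z,z')$ that is bounded below.

The sequences $t\mapsto u_\nu(z+tz')$ are polynomial for one fixed filtration: the lower central series of $H$, with each term repeated sufficiently often. Green and Tao [GT, Theorem 2.9] show that if such a sequence is not $\delta$-equidistributed on $\{1,\dots,T\}$, then some nonzero horizontal character, from a finite set independent of $T$ and of the sequence, has increments $O(1/T)$ modulo $1$ along it. Our orbits are periodic, so we may let $T\to\infty$ through multiples of $p_\nu$.

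After pigeonholing and passing to a subsequence, we obtain a fixed character $a\eta$, with $\eta$ primitive and $a$ a nonzero integer, such that
$$a\eta(u_\nu(z))\equiv a\eta(u_\nu(z+z'))\pmod1\tag{3.2}$$
for a proportion of pairs bounded below.

Write $p=p_\nu$. A $p$-periodic polynomial $P:\mathbb Z\to\mathbb R/\mathbb Z$ of degree less than $p$ with $P(0)=0$ satisfies $pP=0$. Indeed, if $\nabla$ is the forward difference, then
$$0=((1+\nabla)^p-1)P=(1+\nabla B(\nabla))\,p\nabla P$$
for an integer polynomial $B$, and $1+\nabla B(\nabla)$ is invertible on polynomials.

Applying this on lines through $0$ shows that $p\,\eta\circ u_\nu$ is integer-valued. By $(\ast)$ it reduces to a polynomial of bounded degree over $\mathbb F_p$, which vanishes at $0$. By (3.2) and the Schwartz–Zippel lemma, this reduction is zero for large $\nu$. So $\eta\circ u_\nu$ is integer-valued.

Choose $\gamma\in H\cap\Gamma$ with $\eta(\gamma)=1$. Then $u_\nu\gamma^{-\eta(u_\nu)}$ is a lift of bounded degree with values in $\ker\eta$. This contradicts minimality. ∎

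**Lemma 7.** For $n,s\ge1$ and $\beta>0$ there is $M=M(n,s,\beta)$ with the following property. If invertible measure-preserving maps $T_1,\dots,T_n$ of a probability space generate a nilpotent group of step at most $s$, and $\mu(B)\ge\beta$, then
$$\sum_{a=1}^M\mu\Big(\bigcap_iT_i^{-a}B\Big)\ge\frac1M.$$

*Proof.* Leibman's theorem [L] states that under these hypotheses $\mu(\bigcap_iT_i^{-a}B)>0$ for some $a\ge1$. Suppose there is a counterexample for every $M$. Let $\mathcal N$ be the free $s$-step nilpotent group on $n$ generators. Recording visits to $B$ turns each counterexample into an invariant measure on $\{0,1\}^{\mathcal N}$, with $B$ a fixed cylinder. In a weak limit, $B$ has measure at least $\beta$ and all these intersections are null. This contradicts Leibman's theorem. ∎

## 4. The orbit contains the diagonal

Choose coordinates with $Q=2x_+x_-+\sum_{j=1}^{d-2}\delta_jx_j^2$. For $t=(a_1,a_1',\dots,a_{d^2},a_{d^2}')\in W^{2d^2}$ put
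$$w(t)=\prod_{j=1}^{d^2}E_+(a_j)E_-(a_j').$$
Its entries are fixed polynomials in $t$ and the $\delta_j$ over $\mathbb Z[1/2]$, and $w(0)=I$.

A *spherical datum* over a field consists of nonzero scalars $\delta_j$ and vectors $v_1,\dots,v_n$ with $Q(v_1)=\dots=Q(v_n)$. Field automorphisms and ultraproducts take spherical data to spherical data.

**Proposition 8.** Fix $d\ge3$, $n$, $D$, $G/\Gamma$ and a rational subgroup $H\le G^n$. The following holds for all sufficiently large $p$, all $q=p^r$, and all spherical data over $\mathbb F_q$. Let $\phi_1,\dots,\phi_n:V\to G/\Gamma$ be polynomial orbits of degree at most $D$, each taking the value $\Gamma$ somewhere. If
$$\big(\phi_i(x+w(t)v_i)\big)_{i}\in H\Gamma^n/\Gamma^n\quad\text{for all }x,t,$$
then $(\phi_i(x))_i\in H\Gamma^n/\Gamma^n$ for all $x$.

### 4.1. Characteristic zero

Sphericity enters the proof of Theorem 1 only through the next lemma.

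**Lemma 9.** Take a spherical datum over a field $\mathbf F$ of characteristic zero, and polynomials $P_i$ on $\mathbf F^d$. If $\sum_iP_i(x+w(t)v_i)=0$ for all $x,t$, then $\sum_iP_i=0$.

*Proof.* The hypothesis is a polynomial identity with finitely many coefficients, so we may assume $\mathbf F=\mathbb C$.

We first show that the image of $w$ is Zariski dense in $SO(Q)$. Let $U_\pm$ be the subgroups $E_\pm(W)$. The closures of $(U_+U_-)^j$ are irreducible and increasing, so they stabilize by $j=d^2$. The limit is the algebraic group generated by $U_\pm$. Write $(a\wedge b)v=\langle v,a\rangle b-\langle v,b\rangle a$. The Lie algebra of this group contains $e_\pm\wedge W$, and hence
$$[e_+\wedge a,\ e_-\wedge b]=a\wedge b+\langle a,b\rangle\,e_+\wedge e_-\qquad(a,b\in W).$$
As $W\ne0$, these elements span $\mathfrak{so}(Q)$.

Thus $\sum_iP_i(x+gv_i)=0$ for all $g\in SO(Q)$. Change coordinates so that $Q$ is the standard form, and integrate over $SO_d(\mathbb R)$. For fixed $x$, the polynomial $v\mapsto\int P_i(x+gv)\,dg$ is rotation invariant, so it is a polynomial in $Q(v)$. We may therefore replace every $v_i$ by $v_1$. With $P=\sum_iP_i$ we get $\int P(x+gv_1)\,dg=0$. If $P\neq0$, the left side has the same top-degree part in $x$ as $P$, a contradiction. ∎

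### 4.2. A $p$-adic version

A proper subalgebra of a nilpotent Lie algebra over $\mathbb Q$ lies in an ideal of codimension one. So there is a chain $H=H_0<\dots<H_l=G^n$ in which $H_{j-1}$ is the kernel of a primitive horizontal character $\eta_j$ of $H_j$. Choose $\gamma_j\in H_j\cap\Gamma^n$ with $\eta_j(\gamma_j)=1$. Every $y\in G^n$ factors uniquely as
$$y=h(y)\gamma_1^{\rho_1(y)}\cdots\gamma_l^{\rho_l(y)},\qquad h(y)\in H.$$
The map $\rho=(\rho_1,\dots,\rho_l)$ is polynomial over $\mathbb Q$ and has no constant term. It is left $H$-invariant, its zero set is $H$, and
$$y\in H\Gamma^n\iff\rho(y)\in\mathbb Z^l.\tag{4.1}$$

These polynomial formulas define groups $G(K)$ and $H(K)$ over any commutative $\mathbb Q$-algebra $K$. Let $R\subset K$ be a subring containing the finitely many rational coefficients of the group operations, of $\rho$, and of $a\mapsto\gamma_1^{a_1}\cdots\gamma_l^{a_l}$. The factorization gives
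$$y\in H(K)G^n(R)\iff\rho(y)\in R^l.\tag{4.2}$$
In particular, the condition $\rho(y)\in R^l$ is invariant under right multiplication by $G^n(R)$.

Now let $p$ be large. Let $K$ be the unramified extension of $\mathbb Q_p$ with residue field $\mathbb F_q$, and $R$ its ring of integers. Put $Y_K=H(K)G^n(R)/G^n(R)$. Call $\psi:\mathbb F_q^N\to G(K)/G(R)$ *admissible* if
$$\psi(z\bmod p)=u(z)G(R)\qquad(z\in R^N)$$
for a polynomial map $u$ of degree at most $D$ with coefficients in $p^{-D}R$. Precomposition with an affine map over $\mathbb F_q$ preserves admissibility, with the same $D$.

**Lemma 10.** Let $p$ be large in terms of $G/\Gamma,H,d,n,D$. Take any $q=p^r$, any spherical datum over $\mathbb F_q$, and admissible maps $\psi_1,\dots,\psi_n$ on $\mathbb F_q^d$. If $(\psi_i(x+w(t)v_i))_i\in Y_K$ for all $x,t$, then $(\psi_i(x))_i\in Y_K$ for all $x$.

*Proof.* Suppose there are counterexamples with $p_\nu\to\infty$. Let $\mathbf R$ be a nonprincipal ultraproduct of their rings $R_\nu$. It is a Henselian local domain containing $\mathbb Q$. Its maximal ideal is generated by $\pi=(p_\nu)$, and its residue field $\mathbf F$ is the ultraproduct of the fields $\mathbb F_{q_\nu}$.

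A maximal subfield of $\mathbf R$ maps isomorphically onto $\mathbf F$. Otherwise we could enlarge it, lifting a transcendental residue arbitrarily or an algebraic residue by Hensel's lemma. So we may regard $\mathbf F$ as a subfield of $\mathbf R$. Then
$$\mathbf K:=\mathbf R[1/\pi]=J\oplus\mathbf R,\qquad J=\bigoplus_{j\ge1}\mathbf F\pi^{-j},$$
and the $\mathbf F$-subspace $J$ is closed under multiplication.

The lifts of the $\psi_i$ have bounded degrees and bounded pole orders, so they define elements $u_i\in G(\mathbf K[x])$. By (3.1) we can solve coordinate by coordinate for a factorization
$$u_i=u_i^-u_i^+,$$
where $u_i^-$ has coordinates in $J[x]$ and $u_i^+$ has coordinates in $\mathbf R[x]$.

Let $\mathfrak h\subset\mathfrak g^n$ be the rational Lie algebras of $H\le G^n$. For $x_1,\dots,x_n\in\mathbf F^d\subset\mathbf R^d$ we have
$$
\begin{aligned}
\rho\big((u_i(x_i))_i\big)\in\mathbf R^l
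&\iff\rho\big((u_i^-(x_i))_i\big)\in\mathbf R^l\\
&\iff\rho\big((u_i^-(x_i))_i\big)=0\\
&\iff\big(\log u_i^-(x_i)\big)_i\in\mathfrak h\otimes\mathbf K.
\end{aligned}\tag{4.3}
$$
The first equivalence follows from (4.2). The second holds because $\rho$ has no constant term, so it maps points with coordinates in $J$ into $J^l$, and $J\cap\mathbf R=0$.

The spherical data give a spherical datum over $\mathbf F$. The hypothesis of the lemma holds for all lifts of the residues $x+w(t)v_i$. By Łoś's theorem it holds in particular for their lifts in $\mathbf F^d$. Thus
$$\big(\log u_i^-(x+w(t)v_i)\big)_i\in\mathfrak h\otimes\mathbf K\quad\text{for all }x,t\text{ over }\mathbf F.$$
Applying any $\mathbf F$-linear functional on $\mathfrak g^n\otimes\mathbf K$ that vanishes on $\mathfrak h\otimes\mathbf K$ gives an identity of the kind in Lemma 9. That lemma yields $(\log u_i^-(x))_i\in\mathfrak h\otimes\mathbf K$ for every $x\in\mathbf F^d$.

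By (4.3), $\rho((u_i(x))_i)\in\mathbf R^l$ for every such $x$. But the points at which the conclusions fail define a residue in $\mathbf F^d$ for which this is false at every lift. This is a contradiction. ∎

### 4.3. Proof of Proposition 8

*Step 1: the lifts are admissible.* Let $u_i:\mathbb Z^{rd}\to G$ lift $\phi_i$, and choose $z_0$ with $u_i(z_0)\in\Gamma$. For any $z$, the polynomial $a\mapsto u_i(z_0+pa(z-z_0))$ is integer-valued. Expand it in the basis $\binom aj$, $j\le D$, and set $a=1/p$. Since $\binom{1/p}{j}\in p^{-j}\mathbb Z$ for $j<p$, we get
$$u_i(z)\in p^{-D}\mathbb Z^m.\tag{4.4}$$
By $(\ast)$, $u_i$ has coefficients in $p^{-D}R$.

The polynomial $u_i(z)^{-1}u_i(z+pz')$ is integer-valued and has bounded degree. By $(\ast)$ it takes values in $G(R)$ for all $z,z'\in R^{rd}$. Hence $u_i$ defines an admissible map $\psi_i$ on $\mathbb F_q^{rd}=V\otimes_{\mathbb F_p}\mathbb F_q$.

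*Step 2: extension of scalars.* Expand $(x,t)\mapsto x+w(t)v_i$ in an $\mathbb F_p$-basis of $\mathbb F_q$. This gives a polynomial map $\theta_i$ over $\mathbb F_p$ of bounded degree. Lift its coefficients to get an integer polynomial map $\tilde\theta_i$.

By hypothesis and (4.1), $\rho((u_i(\tilde\theta_i(z)))_i)$ is integer-valued, so its coefficients are $p$-integral. By (4.2), $(\psi_i(\theta_i(z)))_i\in Y_K$ even when the coordinates of $z$ range over $\mathbb F_q$.

The algebra isomorphism
$$\mathbb F_q\otimes_{\mathbb F_p}\mathbb F_q\to\mathbb F_q^r,\qquad a\otimes b\mapsto(a^{p^j}b)_{1\le j\le r},$$
gives an $\mathbb F_q$-linear change of coordinates. In the new coordinates our statement reads
$$\Big(\psi_i\big(x_1+w^{(1)}(t_1)v_i^{(1)},\dots,x_r+w^{(r)}(t_r)v_i^{(r)}\big)\Big)_i\in Y_K\tag{4.5}$$
for all choices of the independent variables $x_j,t_j$. The superscript $(j)$ refers to the $j$-th Frobenius conjugate of the spherical datum.

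*Step 3: removing the shifts.* Freeze all variables except $x_1,t_1$. Lemma 10 shows that (4.5) remains true with the first argument replaced by $x_1$. Repeat this for each of the other arguments. The parameters of Lemma 10 never change, so the threshold for $p$ does not depend on $r$.

We conclude that $\rho((u_i(z))_i)\in R^l$ for all $z\in\mathbb Z^{rd}$. This rational vector is therefore $p$-integral. For a prime $\ell\ne p$, the map $\rho$ sends $\mathbb Z_\ell^{mn}$ into $\mathbb Z_\ell^l$, by (4.1) and continuity. So by (4.4) the vector is also $\ell$-integral. Hence it lies in $\mathbb Z^l$, and (4.1) finishes the proof. ∎

## 5. Proof of Theorem 1

**Proposition 11.** Fix $d\ge3$, $n,s,D,L$, $\beta>0$, and a metrized nilmanifold $G/\Gamma$ of step at most $s$. Put $M=M(n,s,\beta/2)$ and $c_1=(\beta/2)^nM^{-2}$. For all large $p$ and all spherical data over $\mathbb F_q$,
$$\mathbb E_{x,t}\prod_iF(\phi(x+w(t)v_i))\ge c_1/2$$
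whenever $\phi:V\to G/\Gamma$ is a polynomial orbit of degree at most $D$, and $F:G/\Gamma\to[0,1]$ is $L$-Lipschitz with $\mathbb E_xF(\phi(x))\ge\beta$.

*Proof.* Take counterexamples with $p_\nu\to\infty$, and put $\Phi_\nu(x,t)=(\phi_\nu(x+w(t)v_i))_i$. Choose $b_\nu$ in a fixed compact subset of $G^n$ with $b_\nu\Gamma^n=\Phi_\nu(0,0)$. Pass to a subsequence along which $b_\nu\to b$, $F_\nu\to F$ uniformly, and the distribution of $\phi_\nu$ converges to a measure $\mu$.

Apply Lemma 6 to $b_\nu^{-1}\Phi_\nu$. We obtain a rational $H\le G^n$ such that, along a subsequence, $\Phi_\nu$ takes values in $b_\nu H\Gamma^n/\Gamma^n$ and its distribution converges to Haar measure $m_Y$ on $Y=bH\Gamma^n/\Gamma^n$.

Proposition 8 applies to the orbits $b_{\nu,i}^{-1}\phi_\nu$, which take the value $\Gamma$ at $v_i$. In the limit it gives
$$(y,\dots,y)\in Y\qquad\text{for all }y\in\operatorname{supp}\mu.\tag{5.1}$$

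Choose an element of $H$ that generates a dense subgroup of the horizontal torus. By the Green–Parry criterion (which also follows from [GT]), all its positive powers are uniquely ergodic on $H/(H\cap\Gamma^n)$. Conjugating by $b$ gives $h=(h_1,\dots,h_n)\in G^n$ whose positive powers are all uniquely ergodic on $Y$.

Each $x+w(t)v_i$ is uniformly distributed in $V$, so every marginal of $m_Y$ equals $\mu$. Hence each $h_i$ preserves $\mu$. By (5.1) and unique ergodicity, for every $a\ge1$,
$$I:=\int F^{\otimes n}\,dm_Y=\lim_{T\to\infty}\frac1T\sum_{j=1}^T\int\prod_iF(h_i^{aj}y)\,d\mu(y).$$

The set $B=\{F\ge\beta/2\}$ has $\mu(B)\ge\beta/2$. Sum over $a\le M$, and apply Lemma 7 with $T_i=h_i^j$ for each $j$. This gives $MI\ge(\beta/2)^n/M$, that is, $I\ge c_1$. But $I$ is the limit of the averages in the counterexamples, so $I\le c_1/2$. ∎

**Fixed dimension.** Translate $X=\{v_1,\dots,v_n\}$ so that its sphere is centred at $0$. Take $s$ from Proposition 4, and $c_1$ from Proposition 11 with $\beta=\alpha/2$. The constant $c_1$ does not depend on the nilmanifold, so we may now choose $\varepsilon\le\alpha/2$ small in terms of $c_1,d,n$.

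Approximate $1_A$ by $F\circ\phi$ using Lemma 5. Then $\mathbb E\,F\circ\phi\ge\alpha/2$. Applying Proposition 11 to each orbit $\phi\circ g$ gives, for large $p$,
$$\mathbb E_{x,g}\prod_iF(\phi(x+gv_i))=\mathbb E_g\mathbb E_{x,t}\prod_iF\big(\phi(g(x+w(t)v_i))\big)\ge c_1/2.$$
By Proposition 4 and telescoping, replacing $F\circ\phi$ by $1_A$ changes the left side by at most $nC(\varepsilon+1/q)^\kappa\le c_1/4$. Hence $\Lambda(X;A)\ge c_1/4$.

**Independence of $d$.** If $d>2n$, then $X$ lies in a nondegenerate subspace $V_0$ of dimension $2n$. For a random rigid motion $\tau$ of $V$, the set $\tau^{-1}A\cap V_0$ has density at least $\alpha/2$ in $V_0$ with probability at least $\alpha/2$. Rigid motions of $V_0$ extend to $V$, so $\Lambda(X;A)$ is the average over $\tau$ of $\Lambda(X;\tau^{-1}A\cap V_0)$, computed in $V_0$. Thus only the dimensions $3\le d\le2n$ are needed.

**Counting copies.** Choose the images $y_1,\dots,y_k$ of a basis of $\operatorname{span}(X-X)$ one at a time, linearly independent and with the correct inner products. Given $y_1,\dots,y_{j-1}$, Witt's theorem supplies one valid $y_j$. Let $T=\{y_1,\dots,y_{j-1}\}^\perp$. It has dimension $d-j+1$, and $\langle y_j,\cdot\rangle$ is nonzero on it.

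* If $Q|_T=0$, then all $q^{d-j}$ vectors $y_j+z$ with $z\in T\cap y_j^\perp$ are valid.
* Otherwise, reflect $y_j$ in $z^\perp$, for $z\in T$ with $Q(z)\langle y_j,z\rangle\ne0$. Distinct lines $\mathbb F_qz$ give distinct valid vectors. There are at least $q^{d-j}(q-3)/(q-1)$ such lines.

So for $q\ge5$ there are at least $2^{-k}q^{(k+1)d-k(k+1)/2}$ labelled congruent copies of $X$ in $V$. A proportion $\Lambda(X;A)$ of them lie in $A$. Dividing by $n!$ and decreasing $c$ completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

We adapt the heptagon of [P], which disproves Graham's conjecture in Euclidean space by means of a derivation of $\mathbb R$. Finite fields have no nonzero derivations. However, formal differentiation obeys the instances of the Leibniz rule that we need on a subgroup of bounded index.

Work first in $\mathbb F_p[T]$. Let $b=2$ if $p\ge5$, and $b=T^3$ if $p=3$. Then $b'=0$ and $b\ne0,\pm1$. Put $\sigma=b^2T^2-(T+1)^2$ and
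$$(a_1,a_2,a_3)=(1,-1,b),\qquad(\lambda_1,\lambda_2,\lambda_3)=(b^2+b,\ b^2-b,\ -2),$$
$$(y_1,y_2,y_3)=\big(2bT+\sigma,\ \ 2bT-\sigma,\ \ b(\sigma+2T+2)\big).$$
With $\kappa=\sigma^2+4b^2T^2$ and $\tau=4bT\sigma$, direct expansion gives
$$y_j^2=\kappa a_j^2+\tau a_j,\qquad y_j'=\sigma'a_j+2b.$$
Consequently
$$\sum\lambda_ja_j=\sum\lambda_ja_j^2=\sum\lambda_jy_j^2=\sum\lambda_jy_jy_j'=0,\qquad\sum\lambda_j(y_j')^2=8b^2(b^2-1).\tag{6.1}$$
The fourth identity follows by differentiating the third.

The polynomials $y_1,y_2$ are coprime, because their sum is a monomial and $y_1(0)=-1$. The $a_j$, the $y_j$, and suitable Bézout coefficients for $y_1,y_2$ all have degree at most $11$.

Write $\mathbb F_q=\mathbb F_p(\theta)$ and evaluate these polynomials at $\theta$. Since $r\ge23$, the elements $b,\ b^2-1,\ y_j,\ \kappa,\ \tau$ remain nonzero. Choose orthogonal $u_0,v_0\in V$ with $Q(u_0)=-\kappa$ and $Q(v_0)=1$, and let
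$$X=\{0\}\cup\{a_ju_0\pm y_jv_0:\ j=1,2,3\}.$$
These seven distinct points lie on the circle with centre $-\tau u_0/(2\kappa)$ and squared radius $-\tau^2/(4\kappa)\ne0$.

Define $\partial(f(\theta))=f'(\theta)$ for $\deg f<r$, and apply $\partial$ coordinatewise on $V$. Let $V_m$ be the subgroup of vectors whose coordinates have degree less than $r-m$ in $\theta$. It has index $p^{md}$.

A congruent copy of $X$ consists of points $z_0$ and $z_j^\pm=z_0+a_ju\pm y_jv$, with $Q(v)=1$. Suppose it lies in $V_{22}$. Then $u=(z_1^++z_1^-)/2-z_0\in V_{22}$. Since $2y_jv=z_j^+-z_j^-$, Bézout's identity gives $v\in V_{11}$. The products $a_ju$ and $y_jv$ therefore involve no reduction modulo the minimal polynomial of $\theta$, and so
$$\partial z_j^\pm=\partial z_0+a_j\partial u\pm(y_j\partial v+y_j'v).$$
Expanding and using (6.1) gives
$$\sum_j\lambda_j\big(Q(\partial z_j^+)+Q(\partial z_j^-)-2Q(\partial z_0)\big)=16b^2(b^2-1)\ne0.\tag{6.2}$$

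Choose an $\mathbb F_p$-linear map $\ell:\mathbb F_q\to\mathbb F_p$ that is nonzero on the right side of (6.2). Colour $z\in V_{22}$ by the triple $(\ell(\lambda_jQ(\partial z)))_{j\le3}$. For a monochromatic copy, $\ell$ would vanish on the left side of (6.2), so there is no such copy.

Translate this colouring to each coset of $V_{22}$, using fresh colours for each coset. This uses at most $p^{22d+3}$ colours. ∎

## 7. Proof of Theorem 3

Identify the affine span of $X$ with $\mathbb F_q^k$, and let $Q_X$ be the induced quadratic form. For any quadratic form $S$, the space $(\mathbb F_q^k,S)$ embeds in a nondegenerate space of dimension $2k-\operatorname{rank}S$, and hence in $V$. For an injective affine isometry $\iota:(\mathbb F_q^k,S)\to V$, put $N(S)=\Lambda(\iota X;A)$. By Witt's theorem this does not depend on $\iota$. We compare $N(Q_X)$ with $N(0)$.

*Step 1: changing the form.* Let $\xi,\xi'$ be affine functions with $\xi\xi'=0$ on $X$, and let $\xi_0,\xi_0'$ be their linear parts. We claim that
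$$N(S_1)=N(S_2)+O(q^{-1/2})\quad\text{if }S_1-S_2\in\mathbb F_q\,\xi_0\xi_0'.\tag{7.1}$$

We may assume $\xi_0\xi_0'\ne0$ and $q\ge5$. Choose $S_0\ne0$ with $S_j=S_0+2s_j\xi_0\xi_0'$ and $s_1,s_2\ne0$. Let $\iota$ embed $(\mathbb F_q^k,S_0)$ linearly. Its image lies in a nondegenerate subspace of dimension at most $2k-1$. Since $d\ge2k+3$, it is orthogonal to a nondegenerate $4$-dimensional subspace $E$.

Let $\mathcal C$ be the set of nonzero isotropic vectors in $E$, so that $|\mathcal C|=q^3+O(q^2)$. If $e,e'\in\mathcal C$ and $\langle e,e'\rangle=s_j$, then $\iota+\xi e+\xi'e'$ is an injective affine isometry for $S_j$.

Fix a rigid motion $\tau$. At each point of $X$ one of $\xi,\xi'$ vanishes. So the condition $\tau(\iota+\xi e+\xi'e')X\subset A$ has the form $(e,e')\in B\times B'$, for some $B,B'\subset\mathcal C$. For $s\ne0$, the incidence bound of Hart and Iosevich [HI] gives
$$\Big|\#\{(e,e')\in B\times B':\langle e,e'\rangle=s\}-\frac{|B||B'|}q\Big|\le q^{3/2}\sqrt{|B||B'|}.$$
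Indeed, for uniform $e'\in E$, any two of the events $\langle e,e'\rangle=s$ are independent or disjoint. The number that occur with $e\in B$ therefore has variance at most $|B|/q$, and Cauchy–Schwarz gives the bound.

Apply the same bound to $\mathcal C\times\mathcal C$. Conditional on $\langle e,e'\rangle=s_j$, the probability of $B\times B'$ is $|B||B'|/|\mathcal C|^2+O(q^{-1/2})$, for both $j=1,2$. Averaging over $\tau$ proves (7.1).

*Step 2: reaching the zero form.* Take barycentric coordinates $x_0,\dots,x_k$ for an affine basis in $X$. Rescale them so that the remaining point has $x_i=1$ for $i$ in some set $I$, and $x_i=0$ otherwise.

A polynomial of degree at most two vanishing on $X$ has the form $\sum_{i<j}a_{ij}x_ix_j$, where the coefficients with $i,j\in I$ sum to zero. It is therefore a linear combination of the products

* $x_ix_j$, with $i\ne j$ and $j\notin I$;
* $x_i(x_j-x_l)$, with $i,j,l\in I$ distinct.

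All these products vanish on $X$. The equation of a sphere through $X$ is such a polynomial, with quadratic part $Q_X$. So $O_k(1)$ applications of (7.1) give
$$\Lambda(X;A)=N(0)+O_k(q^{-1/2}).$$

*Step 3: the zero form.* Fix a totally isotropic $k$-dimensional subspace $\Pi\subset V$. For a random rigid motion $\tau$, the set $A'=\tau^{-1}A\cap\Pi$ has density at least $\alpha/2$ in $\Pi$ with probability at least $\alpha/2$. Fix such a $\tau$.

Let $\sum c_iv_i=0$, with $\sum c_i=0$, be the affine relation among the points of $X$. It has $m\ge3$ nonzero coefficients. A random affine map $\mathbb F_q^k\to\Pi$ sends $X$ to a uniformly random solution of $\sum c_iy_i=0$, and it is injective with probability $1-O(1/q)$.

Green's removal lemma [G] states that if subsets $B_1,\dots,B_m$ of a finite abelian group $\Pi$ admit $o(|\Pi|^{m-1})$ solutions of $\sum b_i=0$, then deleting $o(|\Pi|)$ elements from each destroys all solutions. The sets $c_iA'$ with $c_i\ne0$ admit $|A'|$ coordinatewise disjoint solutions $(c_iy)_i$. Variables with $c_i=0$ are free. So a proportion $\gg_{\alpha,k}1$ of the solutions of $\sum c_iy_i=0$ lie in $A'$.

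Hence $N(0)\gg_{\alpha,k}1$ for large $q$. Step 2 and the count of copies in Section 5 complete the proof. ∎

## References

[C1] P. Candela, *Notes on nilspaces: algebraic aspects*, Discrete Analysis 2017:15.

[C2] P. Candela, *Notes on compact nilspaces*, Discrete Analysis 2017:16.

[CS] P. Candela and B. Szegedy, *Regularity and inverse theorems for uniformity norms on compact abelian groups and nilmanifolds*, J. Reine Angew. Math. 789 (2022); arXiv:1902.01098.

[G] B. Green, *A Szemerédi-type regularity lemma in abelian groups, with applications*, Geom. Funct. Anal. 15 (2005).

[GT] B. Green and T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).

[HI] D. Hart and A. Iosevich, *Sums and products in finite fields: an integral geometric viewpoint*, Contemp. Math. 464 (2008).

[K] B. Kuca, *Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control*, Adv. Math. (2024); arXiv:2304.10793.

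[L] A. Leibman, *Multiple recurrence theorem for measure preserving actions of a nilpotent group*, Geom. Funct. Anal. 8 (1998).

[LMP] N. Lyall, Á. Magyar and H. Parshall, *Spherical configurations over finite fields*, Amer. J. Math. 142 (2020); arXiv:2301.11306.

[M] A. I. Mal'cev, *On a class of homogeneous spaces*, Izv. Akad. Nauk SSSR Ser. Mat. 13 (1949).

[P] D. Pálvölgyi, *A cyclic non-Ramsey heptagon*, arXiv:2609.23327.

[S] W. Sun, *Spherical higher order Fourier analysis over finite fields IV: an application to the Geometric Ramsey Conjecture*, arXiv:2312.06649.
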